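\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\D{\mathcal{D}}
\def\sset{\subseteq}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\mw}{mw}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Automorphism Groups of Enriques Surfaces]{Cohomological Dimensions of Automorphism Groups of Enriques Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the virtual cohomological dimension of the automorphism group of every complex Enriques surface. Mukai conjectured that it equals the largest Mordell--Weil rank of an elliptic fibration of the surface. This is true except for six values of Nikulin's root invariant, for which the dimension is larger by one. All six occur, so the conjecture is false. For three of them the automorphism group is virtually the fundamental group of a closed hyperbolic surface.
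\end{abstract}

\maketitle

Suppose $S$ is a complex Enriques surface. Its nef cone is a chamber for a reflection subgroup of the Coxeter group $E_{10}$, and up to finite groups $\aut S$ is the non-reflection part of that subgroup's normalizer. Each elliptic fibration of $S$ contributes an abelian subgroup of $\aut S$, the Mordell--Weil group of its Jacobian. So the virtual cohomological dimension $\vcd\aut S$ is at least the largest rank $\mw(S)$ of these groups. In 2018 Mukai conjectured that equality holds, for Enriques surfaces and also for Coble and elliptic K3 surfaces; see \cite[conj.~1]{T}. Theorem~\ref{thm-Enriques} settles the Enriques case: the conjecture fails for exactly six root invariants, and then by exactly one. We do not treat the other two classes of surfaces.

The dimension was known to be $8$ for very general $S$ \cite{BP}. It can also be read off for the surfaces whose groups are finite \cite{K,N} or virtually abelian \cite{MMV}, and for the virtually free examples of Mukai--Ohashi \cite{MO} and Allcock--Dolgachev \cite{AD}. Brandhorst and Shimada \cite{BS2} found generators for many families by computer. Kikuta \cite{Ki} proved that $\aut S$ is geometrically finite. For K3 surfaces, Takatsu \cite{T} expressed the dimension in terms of a boundary of the ample cone, and verified the conjecture for certain cones that give sphere packings.

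Our starting point is the method of Borcherds \cite{Bo} and Allcock \cite{A} for normalizers of parabolic subgroups. They cut a chamber along further mirrors and bound the dimension of the dual complex. That bound is too weak here, so we study the cohomology of the dual complex as well. This gives the upper bounds, and it is also how the counterexamples appear. No machine computation is used.

\bigskip
Let $L$ be the even unimodular lattice of signature $(9,1)$, $H$ its hyperbolic space, and $G$ the group of isometries of $L$ preserving the future cone. Roots have norm~$2$ unless we say otherwise. The space $V=L/2L$ carries the quadratic form $q(x)=x^2/2 \bmod 2$, and $G\to O(V)$ is onto. A vector of $V$ is \emph{singular} if $q$ vanishes on it. Two roots in the same class mod~$2$ have inner product $2$ mod~$4$, so their mirrors are equal or disjoint.

A set $X$ of nonsingular vectors is \emph{closed} if $a,b\in X$ and $a\cdot b=1$ imply $a+b\in X$. The roots with classes in $X$ then form the root system of a Coxeter group $W_X$. We write $C_X$ for a chamber, $\Gamma_X$ for the subgroup of $G$ preserving $X$ and $C_X$, and
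$$d(X)=\vcd\Gamma_X\leq\vcd G=8.$$
If $f\in V$ is singular and nonzero then $f^\perp/f\cong E_8/2E_8$, whose nonsingular vectors correspond to the pairs of opposite roots of $E_8$. So the image of $X\cap f^\perp$ defines a root system in $E_8$. We write $r(f)$ for its rank and set
$$m(X)=\max_f\,\bigl(8-r(f)\bigr).$$
Up to $W_X$, each $f$ is the class of a cusp of $C_X$, whose stabilizer in $\Gamma_X$ is virtually $\Z^{8-r(f)}$. Therefore $m(X)\leq d(X)$.

The \emph{components} of $X$ are defined by the relation $a\cdot b=1$. We call $X$ an \emph{ADE set} if each of them is the image of an irreducible ADE root system under a $q$-preserving linear map from its root lattice mod~$2$. In the usual coordinates,
$$A_{n-1}=\{e_i+e_j\}\qquad\hbox{and}\qquad D_n=\{e_i+e_j,\ e_i+e_j+t\}\qquad(1\leq i<j\leq n),$$
where $t$ is singular. The \emph{radical} of a component is the radical of the bilinear form on its span. For these two series it is generated by $t$, if present, and by $z=e_1+\dots+e_n$ if $n$ is even; here $q(z)=n/2$. For $E_7$ it is generated by a nonsingular vector, also called $z$, and for $E_6$ and $E_8$ it is trivial.

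Each component other than $A_1$ contains a \emph{core}, meaning an irreducible subsystem spanning a complement to the radical. This is $A_{2j}$ for $A_{2j}$, $A_{2j+1}$, $D_{2j+1}$ and $D_{2j+2}$, it is $E_6$ for $E_6$ and $E_7$, and it is $E_8$ for $E_8$. The Arf invariant is $1$ for $A_2$, $A_4$, $A_{10}$ and $E_6$, and $0$ for $A_6$, $A_8$, $E_8$ and $V$. In particular cores have rank at most~$8$. The kernel of a $q$-preserving map consists of singular radical vectors, and dividing by one produces just two new kinds of component. These are $A_7^\circ$ and $D_8^\circ$, got from $A_7$ and $D_8$ by setting $z=0$. The \emph{rank} $k(X)$ is the sum of the subscripts of the components.

Write $V_0$ for the orthogonal complement of the cores, and $Z\sset V_0$ for the sum of the radicals of the components. The bilinear form vanishes on $Z$, so
\begin{equation}\label{eq-Z}
\dim Z\leq\tfrac12\dim V_0 .
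\end{equation}
By Witt's theorem, $X$ is determined up to $O(V)$ by the types of its components and the linear relations among their radicals. In naming ADE sets we allow the factors $D_3=A_3$ and $D_2=A_1^2$, with the following convention. \emph{All factors written with the letter $D$ have the same $t$, and there are no further relations except those forced by \eqref{eq-Z}.} We need three sets not covered by this convention:
\begin{itemize}
\item $(A_5A_3A_1)'$, where the generators of the three radicals sum to~$0$;
\item $(D_4A_1^3)'$, where the $A_1$'s are independent vectors $a_1,a_2,a_3$ and the radical of $D_4$ is $\langle a_1+a_2,a_2+a_3\rangle$;
\item $(D_4A_1^4)'$, where the $A_1$'s are independent vectors $a_1,\dots,a_4$ and the radical of $D_4$ is $\langle a_1+a_2,a_3+a_4\rangle$.
\end{itemize}

Now let $\pi:\tilde S\to S$ be the K3 cover. We reverse the signs of the intersection forms, so that $H^2(S,\Z)/\hbox{torsion}=L$. The anti-invariant part $N_-$ of the Picard lattice of $\tilde S$ is positive definite and has no roots. Let $\Phi_S$ be the set of norm~$4$ vectors $v\in N_-$ such that $(\pi^*\alpha+v)/2$ is integral for some $\alpha\in L$. After rescaling it is an ADE root system, and $v\mapsto\alpha\bmod2$ maps it onto an ADE set $X_S$. This is Nikulin's \emph{root invariant} \cite{N}. Since $N_-$ has no roots, only $\pm v$ have the same image as $v$, so $\Phi_S$ and $X_S$ have the same type.

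\begin{theorem}\label{thm-Enriques}
Every complex Enriques surface $S$ satisfies $\vcd\aut S=\mw(S)$, except as follows.
\begin{enumerate}
\item If $X_S$ is $E_7A_1$, $E_6A_2A_1$ or $D_5A_4$ then $\mw(S)=1$ and $\vcd\aut S=2$. In these cases $\aut S$ is virtually the fundamental group of a closed hyperbolic surface.
\item If $X_S$ is $D_6A_2$, $D_4A_4$ or $(A_5A_3A_1)'$ then $\mw(S)=2$ and $\vcd\aut S=3$.
\end{enumerate}
Each of these six root invariants occurs, in a family of dimension $10-k(X_S)$.
\end{theorem}

\begin{remarks}
{\bf (i)} In particular, Mukai's formula holds if $\mw(S)\geq3$, or if $\tilde S$ has Picard number at most~$17$.
{\bf (ii)} The proof of theorem~\ref{thm-lattice} gives the value of $\vcd\aut S$ for each root invariant.
\end{remarks}

\begin{proof}
Put $X=X_S$. The ample cone of $S$ is a chamber of $W_X$, the map $\aut S\to G$ has finite kernel, and its image and $W_X$ generate a group containing the kernel of $G\to O(V)$. These standard facts are collected in \cite[\S3]{BG}. So the image has finite index in $\Gamma_X$. Also $\aut S$ is virtually torsion-free, since $\aut\tilde S$ acts faithfully on cohomology. Therefore $\vcd\aut S=d(X)$. The elliptic fibrations correspond to the cusps of $C_X$, and the Shioda--Tate formula gives $\mw(S)=m(X)$. By theorem~\ref{thm-lattice} below, it remains to exclude $A_4A_2^3$ and to realize the six exceptions.

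The anti-invariant part $L_-$ of $H^2(\tilde S,\Z)$ has rank $12$ and determinant a power of $2$. So the discriminant group of a primitive rank~$10$ sublattice has $3$-rank at most~$2$. If $\Phi_S$ had type $A_4A_2^3$, then $N_-$ would therefore contain an index~$3$ enlargement of $\Z\Phi_S$. This is a rescaled $A_4E_6$ lattice. Its norm~$4$ vectors $v$ satisfy $3v\in\Z\Phi_S$, so they all lie in $\Phi_S$, a contradiction.

Kond\=o's surfaces of types I, V, VI and VII have root invariants $E_8A_1$, $E_7A_2A_1$, $E_6A_4$ and $A_9A_1$ \cite{K,N}. Each exception is the image of a parabolic subsystem $\Phi$ of one of these four root systems. Take a very general period point orthogonal to $\Phi$. Its orthogonal complement in $L_-$ is the saturation of $\Z\Phi$, which lies in the lattice $N_-$ of Kond\=o's surface and so has no roots. By surjectivity of the period map it is the period of an Enriques surface $S$, and $\Phi_S=\Phi$ because $\Phi$ is parabolic.
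\end{proof}

\begin{theorem}\label{thm-lattice}
Suppose $X\neq A_4A_2^3$ is an ADE set. If $X$ is in the first list of theorem~\ref{thm-Enriques}, then $m(X)=1$ and $\Gamma_X$ is virtually a closed hyperbolic surface group. If $X$ is in the second list, then $m(X)=2$ and $d(X)=3$. Otherwise $d(X)=m(X)$.
\end{theorem}

For the bookkeeping we define the \emph{excess} of $X$ as $\ex(X)=d(X)+k(X)-8$, and the \emph{drop} of $f$ as $k(X)-r(f)$. Every drop is at most the excess, and $d(X)=m(X)$ just if some drop equals it. To \emph{shorten} $X$ means to replace a component $A_n$ (possibly $A_1$, $D_3$ or $A_7^\circ$) by the standard $A_{n-1}$ inside it. The \emph{descendants} of $X$ are $X$ and the sets got from it by repeated shortening.

\begin{lemma}\label{lem-shorten}
If $X\sset Y$ then $d(Y)\leq d(X)$, that is, $\ex(Y)\leq\ex(X)+k(Y)-k(X)$. If $X$ is a descendant of $Y$ then $\ex(X)\leq\ex(Y)$.
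\end{lemma}

\begin{proof}
Take stabilizers in a torsion-free finite-index subgroup of $G$ that acts trivially on $V$. If $C_Y\sset C_X$ then the stabilizer of $C_Y$ preserves $C_X$, which proves the first claim. Now suppose $X$ is got by shortening $Y$ once. Any two elements of $Y-X$ have inner product $1$ and sum in $X$. So two mirrors with classes in $Y-X$ can meet only along a mirror of $W_X$. These mirrors therefore cut the interior of $C_X$ into chambers of $W_Y$ in the pattern of a tree. The action on this tree gives $d(X)\leq d(Y)+1$.
\end{proof}

Most of the work is in the next lemma, whose proof we postpone.

\begin{lemma}\label{lem-list}
Each set in the following table has excess at most the number beginning its row.
$$
\begin{array}{c|l}
1& E_8A_1,\ E_7,\ D_9,\ D_8,\ D_7,\ D_6,\ D_4,\ D_3\\[2pt]
2& A_9A_1,\ E_7A_2A_1,\ E_6A_4,\ E_6A_1^2,\ D_8^\circ D_2,\ D_7D_2,\ D_6D_2\\[2pt]
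2& D_5^2,\ D_5D_4,\ D_4^2,\ D_5A_3,\ D_4A_3\\[2pt]
3& A_7^\circ A_2^2,\ A_5^2A_1,\ D_6D_3D_2,\ D_5D_3D_2,\ D_4D_3A_1,\ (D_4A_1^3)'\\[2pt]
4& D_3^4,\ D_4^2D_2^2,\ D_4D_3D_2A_1,\ D_3^2D_2,\ (D_4A_1^4)'
\end{array}
$$
\end{lemma}

\begin{proof}[Proof of theorem~\ref{thm-lattice}]
The six exceptions are treated in lemma~\ref{lem-exceptions}. For every other $X$ we will bound $\ex(X)$ by lemmas \ref{lem-shorten} and~\ref{lem-list}, and exhibit an $f$ whose drop attains the bound. Let $B$ be the set of $A_1$ components and $b=|B|$. Enlarge $Z$ to a subspace $Z'\sset V_0$ of half the dimension, on which the bilinear form vanishes. Note that $q$ is linear on $Z'$. There are four ways to choose $f$.

{\bf (a)} Take $f=e_1+e_2+e_3+e_4$ in one component. Intersecting with $f^\perp$ and then dividing by $f$ has the effect
$$
\begin{array}{ll}
A_{n\geq4}\to A_3A_{n-4}\to A_2A_{n-4},\quad& D_5\to D_4\to A_3,\\
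A_7^\circ\to A_3A_3\to A_2A_2,& D_8^\circ\to D_4D_4\to A_3A_3.
\end{array}
$$
Similarly, a nonzero singular vector in the span of an $E_n$ component gives
$$E_6\to D_5\to A_4,\qquad E_7\to D_6A_1\to A_5A_1,\qquad E_8\to D_8\to A_7.$$
If the component is $A_5$ or $E_7$ and its radical vector $z$ lies in $B$, then the drop is larger by one, because $z$ is identified with the $A_1$ shown.

{\bf (b)} Take $f=a+a'$ with $a,a'$ in different components. Each of these two components which has type $A_{n\geq2}$ loses one in rank. Identifying $a$ with $a'$ loses one more. If the components have a common $t$, then identifying $a+t$ with $a'+t$ loses another; this also applies when $a'$ lies in a factor $D_2$.

{\bf (c)} Suppose all components have type $A$ or $D_4,\dots,D_8$. Suppose $\phi\neq q|_{Z'}$ is a linear function on $Z'$ that is nonzero on the radical of each $A_1$, $D_4$, $D_6$ and $D_8$ component. Then some $f$ has drop at least the number of components. Indeed, $\phi$ extends over the core of each component so that its kernel there has smaller rank. (For type $A$ any nonzero extension works. For $D_n$ the kernel is $A_{n-1}$ if $\phi(t)=1$, and otherwise can be made $D_{n-1}$.) Represent the extension by $f\in V$. Adding $w\in Z'$ to $f$ changes $q(f)$ by $q(w)+\phi(w)$, so we may take $f$ singular.

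{\bf (d)} If all cores are $A_2$, $A_4$ or $A_6$, then some $f$ has drop at least the number of components of type $A$. Choose $y\in V_0$ with $y\cdot w=q(w)$ for all $w\in Z'$. Then $q(y)$ is the Arf invariant of $V_0$. Add to $y$ one element of each $A_2$ and $A_4$ core, and $e_1+e_2+e_3+e_4$ for each $A_6$ core. The sum is singular and is orthogonal to no component.

Now we go through the possibilities for the cores. If there are none then (d) gives $m(X)=8$.

\smallskip
\emph{Core $A_2$.} Here $\ex\leq1+b$. For $A_2B$ and $A_3B$ use (d). For $D_4B$ use (c), unless the span of $B$ contains the radical of $D_4$. In that case $X$ contains $(D_4A_1^3)'$ or $(D_4A_1^4)'$, since $\dim Z\leq4$. So $\ex\leq b$ and we use (d).

\emph{Core $A_4$.} For $A_4$, $A_5$ and $D_5$ we have $\ex\leq2$, and for $A_5\cup\{z\}$ we have $\ex\leq3$; use (a). Any other $A_nB$ contains $A_nA_1$, a descendant of $A_9A_1$. So $\ex\leq1+b$ and we use (d).

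For $D_5B$ with $b\geq1$, and for $D_6B$, we also have $\ex\leq1+b$, from $D_5A_3$ and $D_6$. There are four nonsingular vectors in $Z'$, and we may choose $\phi$ to be $1$ on any two and $0$ on the others. So (c) applies if $b\leq2$ and $X\neq D_6D_2$. Otherwise $X$ contains $D_6D_2$, or the set got from $D_5D_3D_2$ or $D_6D_3D_2$ by shortening $D_3$ to $A_1$. Then $\ex\leq b$ and we use (d).

\emph{Cores $A_2^2$.} Let $T_1,T_2$ be the radicals of the two large components, of orders $1$, $2$ or $4$. Applying (b) to these components gives $r(f)=|T_1\cup T_2|+b$. Suppose $b=0$. Then $r(f)\leq6$ by \eqref{eq-Z}. According as $r(f)=1,\dots,6$, the set $X$ contains
$$A_2,\quad A_3,\quad A_3^2,\quad D_4A_2,\quad D_4A_3\quad\hbox{or}\quad D_4^2.$$
These have $d\leq7,6,5,4,3,2$ respectively, as required.

Now suppose $b\geq1$. If both components have type $A$ then $\ex\leq2+b$ and (d) applies, with the one exception $D_3^2A_1$. The bound comes from $A_5^2A_1$ when they have no common $t$, and from $D_3^4$ or $D_3^2D_2$ when they do and $b\geq2$. For $D_3^2A_1$ we have $\ex\leq4$ and use (b). If just one component is $D_4$, then for $b\leq2$ we get $\ex\leq2+b$ from $D_4D_3A_1$ and use (c). For $b\geq3$ we get $\ex\leq1+b$ from $D_4D_3D_2A_1$ and use (d). If both are $D_4$, then $T_1=T_2$ and $X$ is a descendant of $D_4^2D_2^2$, while (b) gives drop~$4$.

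\smallskip
In all remaining cases $\dim Z\leq2$ and so $b\leq2$.

\emph{Core $A_6$.} The sets $A_6$, $A_7$ and $D_8^\circ B$ have $\ex\leq2$, and $A_7^\circ B$ has $\ex\leq3$; use (a). For $A_6B$ and $A_7B$ with $b\geq1$ we have $\ex\leq1+b$; use (d). For $D_7$, $D_7A_1$ and $D_8$ we have $\ex\leq1+b$; use (c). This leaves $D_7D_2$, for which we use (b).

\emph{Core $E_6$.} Apart from $E_7A_1$, we have $E_7$ and descendants of $E_6A_1^2$ and $E_7A_2A_1$. In the last case $z\in B$. Use (a).

\emph{Cores $A_4A_2$.} If $Z$ is a totally singular plane then $X$ is $D_4A_4$, $D_5A_3$ or $D_5D_4$, and (c) treats the last two. Otherwise we may take $Z'=\{0,t,z,z+t\}$ with $t$ singular and $z$ not. The first component is $A_4$, $A_5$, $D_5$ or $D_6$, and the second is $A_2$ or $D_3$.

If the first has type $D$ then $X$ is a descendant of $D_5D_3D_2$ or $D_6D_3D_2$, so $\ex\leq3$. We get drop $3$ from (b) if the second is $D_3$, from (c) if $b=1$, and from (d) if $b=2$. This leaves $D_6A_2$ and $D_5A_2$. The latter is a descendant of $D_5A_3$ and we use (b).

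If the first has type $A$ and $b\leq1$, then $X$ is $(A_5A_3A_1)'$ or a descendant of $A_5^2A_1$ or $A_7^\circ A_2^2$, and for the descendants we use (b). If $b=2$ then deleting a suitable element of $B$ leaves such a descendant. So $\ex\leq4$ and we use (d).

\emph{Cores $A_2^3$.} Here $V_0$ has no totally singular plane, so all $A_3$ components have the same $t$. If $b\geq1$ then $D_3^4$ gives $\ex\leq3+b$; use (d). If $b=0$ use (b): the excess is at most $4$, and at most $3$ when there are fewer than two $A_3$'s, by $A_7^\circ A_2^2$.

\emph{Cores of total rank $8$ or $10$.} Now $\dim Z\leq1$. For cores $A_6A_2$ and $A_4A_2^2$ the plane $V_0$ has no nonzero singular vector. In rank $10$ the Arf invariant allows only $E_6A_4$, $A_6A_2^2$ and $A_4A_2^3$. We set aside $E_6A_2A_1$, $D_5A_4$ and $A_4A_2^3$, and also $D_9$ and $D_5^2$, which have $d=0$. What remains is as follows.
$$
\begin{array}{l|l|c|c}
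\hbox{cores}&\hbox{descendant of}&\ex\leq&f\\ \hline
E_8&E_8A_1&1&\hbox{(a)}\\
A_8&A_9A_1&2&\hbox{(a)}\\
E_6A_2,\ E_6A_4&E_6A_4\hbox{ or }E_7A_2A_1&2&\hbox{(b)}\\
A_6A_2,\ A_6A_2^2&A_7^\circ A_2^2&3&\hbox{(b)}\\
A_4^2&A_5^2A_1&3&\hbox{(b)}\\
A_4A_2^2&A_7^\circ A_2^2\hbox{, after deleting }B&3+b&\hbox{(d)}\\
A_2^4&D_3^4\hbox{, after deleting }B&4+b&\hbox{(d)}
\end{array}
$$
This exhausts the cases.
\end{proof}

\bigskip
We turn to lemma~\ref{lem-list}. For twelve of its sets $Y$ the claim is that $\Gamma_Y$ is finite, or equivalently that $C_Y$ has finite volume. We will treat most of the other sets by tiling their chambers with copies of these twelve polyhedra.

Four of the twelve are $E_8A_1$, $E_7A_2A_1$, $E_6A_4$ and $A_9A_1$, the root invariants of surfaces with finite automorphism group \cite{K,N}. We need parts of two of their diagrams. For $E_6A_4$, the simple roots with classes in $A_4$ are ten roots $\alpha_{ij}$ of class $e_i+e_j$, indexed by the edges of the complete graph $K_5$. Two of them have inner product $-1$ if the edges meet and $0$ otherwise; see \cite{K,AD}. For $E_7A_2A_1$, the simple roots with classes in $A_2$ are six roots $F_{ij}$ indexed by the edges of $K_4$, and those with class in $A_1$ are $G_1,\dots,G_4$. Their nonzero inner products are
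$$F_{ij}\cdot F_{ik}=-1,\qquad F_{ij}\cdot F_{kl}=F_{ij}\cdot G_k=G_i\cdot G_j=-2,$$
where $i,j,k,l$ are distinct; see \cite{MO}.

Two more come from Borcherds' method \cite{Bo}. The lattice embeddings we use were classified by Brandhorst and Shimada \cite{BS1}, and we include the short argument for completeness.

\begin{lemma}\label{lem-Conway}
$\Gamma_Y$ is finite for $Y=A_7^\circ A_2^2$ and $Y=A_5^2A_1$.
\end{lemma}

\begin{proof}
In the first case let $M$ be the root lattice $D_8\oplus D_4^{\oplus2}$. In the second let it be generated by $D_6^{\oplus2}\oplus A_1^{\oplus4}$ and the norm~$4$ vector whose components are a unit vector in each $D_6^*$ and half a root in each $A_1$. Then $M$ is even of rank $16$ and $M^*/M\cong(\Z/2)^6$. All norms in $M^*$ are integers, and the norm $1$ occurs. So $x^2/2$ is a nondegenerate quadratic form on $M/2M^*\cong\F_2^{10}$. By Milgram's formula we may identify this space with $V$, and the roots of $M$ then map onto $Y$.

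The pairs $(\alpha,x)\in L\oplus M$ with equal images in $V$, given the norm $(\alpha^2+x^2)/2$, form the even unimodular lattice of signature $(25,1)$. Its roots whose mirrors cut $H$ in a hyperplane are those with $\alpha^2=x^2=2$, and they cut out the mirrors of $W_Y$. Its roots whose mirrors contain $H$ are the $(0,x)$ with $x/2$ a unit vector of $M^*$. So $C_Y$ lies in a finite nonzero number of its chambers, and each of these has a simple root $(0,x)$. By Conway's theorem \cite{C}, each chamber has an isotropic vector whose inner product with every simple root is $-1$. For our chambers this vector has nonzero $M$-component, hence timelike $L$-component. The subgroup of $\Gamma_Y$ acting trivially on $V$ extends by the identity on $M$. So it permutes finitely many points of $H$, and is finite.
\end{proof}

The last six come from rational elliptic surfaces. Suppose $Y=D_{n_1}D_{n_2}\cdots$, so that $Y+t=Y$, and let $R=A_{n_1-1}A_{n_2-1}\cdots\sset E_8$ be its root system at $f=t$. Write $L=\langle\kappa,\kappa'\rangle\oplus E_8$, where $\kappa$ and $\kappa'$ are isotropic, $\kappa\cdot\kappa'=-1$, and $\kappa$ has class $t$. Then $I=\langle\kappa'\pm\kappa/2\rangle\oplus E_8$ is the odd unimodular lattice, and it contains the roots of $W_Y$. If $u\in I$ has norm~$1$ then $2u$ has class $t$, so its reflection normalizes $W_Y$.

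Vinberg's simplex for $I$ has an $\tilde E_8$ diagram of norm~$2$ simple roots, whose null vector we may take to be $\kappa$, and one simple root of norm~$1$ \cite{V}. The union of its $W(\tilde E_8)$-translates is therefore a chamber for the norm~$1$ reflections. The simple roots of this chamber are the $u$ with $u^2=1$ and $u\cdot\kappa=-1$, and the only norm~$2$ mirrors meeting its interior are those through $\kappa$.

It follows that the group generated by $W_Y$ and the norm~$1$ reflections has a chamber $C'$ with two kinds of simple roots. First, for each factor $D_n$ there is an $\tilde A_{n-1}$ diagram whose roots sum to $\kappa$. We picture these roots as the \emph{edges} of an $n$-gon with vertices $1,\dots,n$, the edge from $i$ to $i+1$ having class $e_i+e_{i+1}$ mod~$t$. Second, there is the set $U$ of \emph{sections}. These are the $u$ above that meet one edge of each polygon, with inner product $-1$, and are orthogonal to the other edges. All bonds between edges and sections are even, so the group is $W_Y\rtimes W_U$. Hence $C_Y=W_UC'$, and the simple roots of $W_Y$ are the $W_U$-images of the edges.

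If $R$ has rank $8$ then $C'$ is a finite union of simplices. The sections are indexed by the glue code $E_8/\Z R$, whose words record the edges they meet. We use the following six cases, which are those of Beauville's elliptic surfaces \cite{Be}.
$$
\begin{array}{l|l|l}
Y&U&\hbox{edges met by a section}\\ \hline
D_9&s\in\Z/3&3s\\
D_8^\circ D_2&s\in\Z/4&(2s,s)\\
D_5^2&s\in\Z/5&(s,2s)\\
D_6D_3D_2&s\in\Z/6&(s,s,s)\\
D_4^2D_2^2&(s,s')\in\Z/4\times\Z/2&(s,s+2s',s+s',s')\\
D_3^4&(s,s')\in(\Z/3)^2&(s,s',s+s',s-s')
\end{array}
$$
Every nonzero glue class has minimal norm~$2$, so distinct sections are orthogonal. Thus $W_U$ is finite and $C_Y$ has finite volume. A simple root \emph{over} an edge $c$ is specified by choosing a sign for each section meeting $c$, and changing one sign adds $t$ to its class. Roots over edges $c$ and $c'$, possibly equal, have inner product
\begin{equation}\label{eq-signs}
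c\cdot c'-2\,\#\{\hbox{common sections at which their signs disagree}\}.
\end{equation}

The same description handles two of the sets in lemma~\ref{lem-list} directly.

\begin{lemma}\label{lem-small-D}
$d(D_n)\leq9-n$ for $n=3$ and $n=4$.
\end{lemma}

\begin{proof}
Put $Y=D_n$. Removing small horoballs from $C_Y$ leaves a contractible $9$-manifold with boundary, on which $\Gamma_Y$ acts properly and cocompactly. So $d(Y)$ is the top degree of its compactly supported cohomology \cite[ch.~VIII]{Br}. Now regard $C_Y$ and $C'$ as including their rational cusps, as unions of closed Vinberg simplices. Every cusp lies on a wall of $C_Y$, because $Y$ contains $A_2$. By Poincar\'e duality and excision, we must show that $H_j(C_Y,\partial C_Y)=0$ for $j\leq n-1$.

Filter $C_Y=W_UC'$ by length in $W_U$. The chamber $wC'$ contributes the homology of $C'$ relative to a union of facets, namely those of the $n$ edges and those of the descent set $\sigma$ of $w$. Here $\sigma$ is a finite set of mutually orthogonal sections. The nerve of this union consists of the sets of these roots with positive semidefinite span. It suffices to show that its reduced homology vanishes in degrees ${}\leq n-2$. The $n$ edges span a simplex of the nerve. For $\emptyset\neq\tau\sset\sigma$, let $S_\tau$ be the complex of sets of edges which together with $\tau$ have semidefinite span. Filtering by $|\tau|$, it is enough to prove
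$$\tilde H_i(S_\tau)=0\quad\hbox{for}\quad i\leq n-2-|\tau|.$$

Projecting orthogonally to $\tau$ lowers the norm of each edge by the number of members of $\tau$ meeting it, and changes no other inner product. If $|\tau|=1$ then $S_\tau$ consists of all proper sets of edges, so it is an $(n-2)$-sphere. If $|\tau|=n-1$ then some edge meets no member of $\tau$, so $S_\tau$ is nonempty. If $n=4$ and $|\tau|=2$ then opposite edges are joined in $S_\tau$. Also, some two adjacent edges have projected norms ${}\geq1$ and so are joined. Hence $S_\tau$ is connected. For $|\tau|\geq n$ there is nothing to prove.
\end{proof}

\bigskip
Now suppose $X\sset Y$ and that $C_Y$ has finite volume. The copies of $C_Y$ tile $C_X$, and we let $\D$ be the dual complex of the induced decomposition of the interior of $C_X$. As in \cite{A}, it is contractible because it is a deformation retract of this convex set. A torsion-free finite-index subgroup $\Gamma_0\sset\Gamma_X$ acts freely and cocompactly on it.

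For a $W_Y$-conjugate $X'$ of $X$, define a simplicial complex $\Lambda(X')$ as follows. Its simplices are the spherical sets $J$ of simple roots of $W_Y$ whose root systems contain no root with class in $X'$. The vertices of $\D$ are the $w\in W_Y$ with $wC_Y\sset C_X$, and the cells at $w$ are the cosets $wW_J$ with $J\in\Lambda(w^{-1}X)$. So we call the $\Lambda(X')$ the \emph{links}.

We grade the augmented cochains of a simplicial complex $\Lambda$ by number of vertices. Its \emph{Leray number} $\lambda(\Lambda)$ is the largest degree in which some full subcomplex has nonzero integral cohomology. The next lemma uses the filtration by length that Davis \cite{D} applied to Coxeter groups.

\begin{lemma}\label{lem-Leray}
$d(X)$ is at most the largest Leray number of a link.
\end{lemma}

\begin{proof}
$d(X)$ is the top degree of $H_c^*(\D)$. Each cell has a unique shortest vertex. The cochains supported on cells whose shortest vertex has length ${}\leq p$ form a subcomplex, and the union of these subcomplexes is $C_c^*(\D)$. The $p$th graded piece is a sum over the vertices $w$ of length $p$. The summand for $w$ is the cochain complex of the full subcomplex of $\Lambda(w^{-1}X)$ on the simple roots whose reflections lengthen $w$.
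\end{proof}

We use two elementary facts about $\lambda$. First, suppose the largest simplices have $p$ vertices, and that they can be removed one at a time through free codimension~$1$ faces. Then no subcomplex has cohomology in degree~$p$. Second, suppose $\mathcal{B}$ is a set of pairwise nonadjacent vertices, for example simple roots all in one class. Then Mayer--Vietoris gives
\begin{equation}\label{eq-delete}
\lambda(\Lambda)\leq\max_{\beta\in\mathcal{B}}\,\bigl\{\lambda(\Lambda-\mathcal{B}),\ 1+\lambda(\mathrm{lk}\,\beta)\bigr\}.
\end{equation}

Suppose $Y$ is one of the six sets in the table of glue codes, and we replace a factor $D_n$ by $D_{n-j}$. A conjugate of $D_{n-j}$ is described by \emph{marking} the $j$ vertices of the $n$-gon that it does not involve. The \emph{support} of a set of simple roots is the set of edges they lie over. For a spherical set it is a union of disjoint arcs. Such a set is a simplex of the link just if each arc contains at most one unmarked vertex. In particular its support has at most $j$ edges.

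\begin{lemma}\label{lem-polygon}
Suppose $j\leq3$. Let $\Lambda$ be a full subcomplex of this link which has, over each edge, either at most one root or else an orthogonal pair of roots. In the latter case call the edge double. Then $\lambda(\Lambda)\leq j+1$. If no $j$ consecutive edges include two double edges then $\lambda(\Lambda)\leq j$.
\end{lemma}

\begin{proof}
The hypotheses pass to full subcomplexes, so it suffices to consider the cohomology of $\Lambda$ itself. Filter its cochains by support. Each graded piece is a tensor product with one factor for each arc, spanned by the spherical sets whose support is that arc. If the arc has $\ell$ edges then the root systems of these sets embed in $D_{\ell+1}$, so the factor vanishes above degree $\ell+1$.

We claim that if at most one edge of the arc is double, then the factor has no cohomology above degree $\ell$. This is clear if none is double. If an end edge is double then the roots over the arc form a spherical set, and the factor is a surjection $\Z^2\to\Z$ in degrees $\ell$ and $\ell+1$. Otherwise $\ell=3$ and the four roots form an $\tilde A_3$ diagram, so there is nothing in degree~$4$. The lemma follows, since at most one arc has $\ell>1$.
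\end{proof}

\begin{proof}[Proof of lemma~\ref{lem-list}]
We have dealt with the twelve finite cases and with $D_3$ and $D_4$. For the rest we use lemma~\ref{lem-Leray}.

For $E_7\sset E_7A_2A_1$, the largest simplices of the link are the triangles $F_{ij}F_{ik}G_i$, and the face $F_{ij}F_{ik}$ is free. For $E_6A_1^2\sset E_6A_4$, each largest simplex is a two-edge path in $K_5$ together with the edge disjoint from it, and the path is a free face. So $d\leq2$ in both cases.

By \eqref{eq-signs}, an edge meeting exactly one section is double. So lemma~\ref{lem-polygon}, applied to the first polygon of $D_9$, $D_8^\circ D_2$, $D_5^2$ and $D_6D_3D_2$, gives
\begin{gather*}
d(D_{9-j})\leq j\quad(j\leq3),\qquad d(D_{8-j}D_2)\leq j\quad(j=1,2),\\
d(D_5D_4)\leq1,\qquad d(D_5D_3D_2)\leq1,\qquad d(D_3^2D_2)\leq4.
\end{gather*}

For $D_4D_3A_1\sset D_6D_3D_2$ we mark two vertices of the hexagon and delete one element of $D_2$. Let $\mathcal{B}$ be the set of simple roots in the deleted class. Then $\lambda(\Lambda-\mathcal{B})\leq3$. Being adjacent to $\beta\in\mathcal{B}$ fixes the signs over three alternate edges of the hexagon, so $\lambda(\mathrm{lk}\,\beta)\leq2$. By \eqref{eq-delete}, $d\leq3$.

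Next take $Y=D_4^2D_2^2$ and mark vertices of the first square. Each of its edges meets two sections, and shares exactly one with each edge of each $2$-gon. So the roots over the square that are orthogonal to a given root $\beta$ over a $2$-gon make all four edges double. There are three cases.

For $D_4D_3D_2A_1$ we mark one vertex and delete one $A_1$. With $\mathcal{B}$ as before, $\Lambda-\mathcal{B}$ is a graph and $\lambda(\mathrm{lk}\,\beta)\leq1$. So $d\leq2$.

For $(D_4A_1^4)'$ we mark two vertices and delete one element from each of the two original $D_2$ factors. The part of the link over the square has no simplex with more than $4$ vertices. The part of this adjacent to a root over one $2$-gon has $\lambda\leq3$. Roots over the two different $2$-gons fix the same sign on two opposite edges of the square, and both signs on the other two. So the part adjacent to both has $\lambda\leq2$. Applying \eqref{eq-delete} for one $2$-gon and then the other gives $d\leq4$.

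For $(D_4A_1^3)'$ we mark three vertices, which deletes the first $D_4$, and we delete one $A_1$. A largest simplex consists of a root $\beta$ and four roots over the square. These have type $D_4$ and lie over three edges, or have type $A_1^4$ and lie over two opposite edges. In the $D_4$ case they determine $\beta$. Indeed, the two roots over the same edge agree at only one section, which determines the edge under $\beta$. Three of the signs of $\beta$ are then forced, and its class fixes the fourth. After removing these simplices, each simplex of the other kind has a free face, got by omitting one root over the square. So $d\leq4$.

Finally take $Y=D_5^2$. For each section $s$ there are simple roots $x_s^\pm$ over the first pentagon and $y_s^\pm$ over the second. An $x$ and a $y$ are orthogonal except that $x_s^\epsilon\cdot y_s^{-\epsilon}=-2$. Let $\Lambda_0$ be a link for the set got by replacing the second $D_5$ by $D_4$, $A_4$ or $A_3\sset A_4$. We claim that no subcomplex of $\Lambda_0$, full or not, has cohomology above degree $p$, where $p=1$, $2$ and $2$ respectively.

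For $D_4$ the link is two disjoint segments. A conjugate of $A_4$ is the kernel in $D_5$ of a linear function $\phi$ with $\phi(t)=1$. So its link has one root over each edge, and two are joined just if their edges are disjoint. This is a $5$-cycle. A conjugate of $A_3$ is the intersection of such a kernel with the $D_4$ defined by one mark. An arc in the support of a simplex has at most two unmarked vertices, and if it has two then it carries only one root over each edge. So a largest simplex has two roots over an arc containing the mark, and one root over an edge disjoint from that arc. If the arc has two edges then the first two roots form a free face. After removing those simplices, the others have a free face got by omitting one of the first two roots. This proves the claim, and with it $d(D_5A_3)\leq2$.

Now also mark one vertex of the first pentagon. This adds the vertices $x_s^\pm$ for two values of $s$, and no simplex involves both values. In any full subcomplex, the union of the closed stars of $x_s^+$ and $x_s^-$ is empty or contractible, and meets the rest in a subcomplex of $\Lambda_0$. So $\lambda\leq p+1$. That is,
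\begin{equation}\label{eq-D4}
d(D_4^2)\leq2,\qquad d(D_4A_4)\leq3,\qquad d(D_4A_3)\leq3.
\end{equation}
This completes the table.
\end{proof}

In the six remaining cases the dual complex contains cycles that the cusps do not account for.

\begin{lemma}\label{lem-exceptions}
Theorem~\ref{thm-lattice} holds for the six sets listed in theorem~\ref{thm-Enriques}.
\end{lemma}

\begin{proof}
We have just seen that the links for $D_5A_4\sset D_5^2$ are $5$-cycles. For $E_6A_2A_1\sset E_6A_4$, the vertices of a link are the edges of a $K_{3,2}\sset K_5$, and two are joined when disjoint. This is a $6$-cycle. For $E_7A_1\sset E_7A_2A_1$ we take the $A_1$ inside $A_2$. If it is the class of $F_{12}$ and $F_{34}$, then the link is the $8$-cycle
$$G_1,\ F_{13},\ G_3,\ F_{23},\ G_2,\ F_{24},\ G_4,\ F_{14}.$$
In each case adjacent roots are orthogonal, so the $2$-cells of $\D$ are squares. Hence $\D$ is the tiling of the hyperbolic plane with $5$, $6$ or $8$ squares at each vertex, and $\Gamma_0$ is a closed hyperbolic surface group. It contains no $\Z^2$, so $m\leq1$, and choice (a) of $f$ shows $m=1$.

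For the other three sets, choice (b) shows $m\geq2$. To get $m=2$ we must bound all drops by $2$ for $D_6A_2$ and $D_4A_4$, and by $3$ for $(A_5A_3A_1)'$. Intersecting with $f^\perp$ lowers the rank of a component by at most one, by the Borel--de~Siebenthal description of such subsystems. This suffices unless $f$ is a sum of two elements of $X$. In that case $f$ determines their components: the only relation between components is that of $(A_5A_3A_1)'$, and it involves at least six elements. If the components differ then the drop is exactly as in (b). If they coincide then $f$ is a radical vector or is conjugate to $e_1+e_2+e_3+e_4$, and the drop is at most $2$. So $m=2$, and it remains to show $d=3$.

\smallskip
\emph{The case $D_6A_2\sset D_6D_3D_2$.} A link has as vertices all $16$ roots $\beta$ over the $2$-gon, and six roots $\gamma$ over the triangle. There are two $\gamma$'s over each edge, with opposite signs at both sections. No two $\gamma$'s are adjacent, as in the proof of lemma~\ref{lem-shorten}. So the largest simplices are the triangles $\gamma\beta\beta'$, where $\beta$ and $\beta'$ lie over the same edge and differ at one of its three sections. Each edge of the triangle meets exactly one of these three sections. Given $\beta\beta'$, there is one choice of $\gamma$ for each of the two sections where they agree. Given $\gamma\beta$, there is one choice of $\beta'$ for each of the two sections of $\beta$ not shared with $\gamma$. So $\D$ is a $3$-dimensional cube complex with every square in exactly two cubes. The sum of all cubes is a nonzero element of $H_3(\D/\Gamma_0;\F_2)$, so $d=3$.

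\smallskip
\emph{The case $D_4A_4\sset D_5^2$.} By \eqref{eq-D4} we need only $d\geq3$. Through its action on $V$, the group $W_Y$ maps onto $W(D_5)\times W(D_5)$. The first factor permutes the ten vectors $\pm e_i\in\Z^5$, and the second permutes the sixteen conjugates of $A_4$. Make these two sets into the vertices of square complexes $P$ and $F$. There is a labeled edge for each pair exchanged by a simple reflection, and a square for each orbit of size~$4$ under two commuting simple reflections. Then $P$ is a ring of five squares $Q_s$ meeting at corners, the sides of $Q_s$ being labeled alternately $x_s^+$ and $x_s^-$. The links of $F$ are $5$-cycles, so $F$ is a closed surface.

Let $\bar\D\sset P\times F$ consist of the product cells that do not involve both $x_s^\epsilon$ and $y_s^{-\epsilon}$ for any $s$ and $\epsilon$. Let $v$ be a vertex whose stabilizer in $W(D_5)^2$ is $W(D_4)\times W(A_4)$. The map $w\mapsto w^{-1}v$ defines a map $\D\to\bar\D$ which is an isomorphism on links, hence a covering. Its deck group lies in $\Gamma_X$. So it suffices to find a nonzero class in $H_3(\bar\D)$, with integer coefficients twisted by the orientation of $F$.

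Forgetting signs maps $P$ to the first pentagon, which we orient and call $S^1$. Let $c_s^\epsilon$ be the sum of the two edges labeled $x_s^\epsilon$, oriented accordingly. Then $c_s^+-c_s^-=\partial Q_s$, and $\sum_sc_s^+$ is a cycle of degree~$2$ over $S^1$. For each $s$ write $[F]=F_s^++F_s^-$, where $F_s^-$ is the sum of the squares having a side labeled $y_s^-$. No edge of $\partial F_s^+$ is labeled $y_s^+$ or $y_s^-$. Therefore
$$\sum_s\bigl(c_s^+\times F_s^++c_s^-\times F_s^-+Q_s\times\partial F_s^+\bigr)$$
lies in $\bar\D$. Its boundary is $\sum_s\partial c_s^+\times[F]=0$, and it maps to twice the fundamental class of $S^1\times F$. So its class is nonzero.

\smallskip
\emph{The case $(A_5A_3A_1)'\sset D_6D_3D_2$.} This set contains the descendant $A_5A_3$ of $A_5^2A_1$, so $d\leq3$. A conjugate of $A_5$ is the kernel in $D_6$ of a linear function $\phi$ with $\phi(t)=1$. If $z$ is its radical vector then $D_2=\{z,z+t\}$, and our $A_1$ is $z+t$. So a link has as vertices one root $y_s$ over each edge $s\in\Z/6$ of the hexagon, with $\phi(y_s)=1$, and the roots $\beta$ of class $z$ over the $2$-gon. Two $y$'s are adjacent just if their edges are disjoint. Call a root over the $2$-gon \emph{even} if its edge meets the sections $0$, $2$ and $4$. It is then orthogonal to $y_1$, $y_3$ and $y_5$.

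Let $\beta_0$ be the even root whose signs agree with those of $y_0$, $y_2$ and $y_4$. We claim that $x=\beta_0+y_0+y_2+y_4$ lies in $2L$. After applying $W_U$ we may suppose the four roots are edges. Then $x/2$ lies in $E_8$ modulo $\kappa$, because $(3,0,1)$ is a glue word. The $\kappa$-coordinate of $x$ is even because $x$ has inner product $-2$ with the section $0$. This proves the claim. So $\phi(\beta_0)=1$ and $\beta_0$ has class $z+t$. The four even vertices $\beta$ of the link therefore differ from $\beta_0$ in an odd number of signs. One is orthogonal to none of $y_0,y_2,y_4$, and the others are orthogonal to the three pairs of them.

Let $\zeta$ be the mod~$2$ sum of all cubes in $\D/\Gamma_0$ of the types
$$y_0y_2y_4,\qquad\beta y_sy_{s'},\qquad\beta y_sy_{s+3},\qquad\hbox{with $\beta$, $s$ and $s'$ even.}$$
By the previous paragraph, each square $y_sy_{s'}$, $y_sy_{s+3}$ or $\beta y_s$ with $\beta,s,s'$ even lies in exactly two of these cubes. So $\partial\zeta$ lies in $\mathcal{E}/\Gamma_0$, where $\mathcal{E}$ consists of the cells involving only even $\beta$'s and $y_1,y_3,y_5$. Each component of $\mathcal{E}$ is the product of a cube and a tree, so $H_2(\mathcal{E}/\Gamma_0;\F_2)=0$. Adding to $\zeta$ a suitable chain in $\mathcal{E}/\Gamma_0$ therefore gives a $3$-cycle. It still contains the cubes $\beta y_sy_{s+3}$, which are maximal cells, so it is not a boundary. Thus $d=3$.
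\end{proof}

The counterexample $E_6A_2A_1$ has a simple geometric picture. Kond\=o's surface of type VI comes from the Hessian of the Clebsch cubic, and its curves $\alpha_{ij}$ come from the ten Eckardt points; see \cite{AD}. Our surfaces are the deformations of it that keep the other ten curves and $\alpha_{12}$, $\alpha_{13}$, $\alpha_{23}$ and $\alpha_{45}$. The conjugates of $A_2A_1$ in $A_4$ correspond to the ways of placing two counters on distinct vertices of $K_5$. Crossing a wall slides one counter along an edge, and a square slides both along disjoint edges. So $\D$ is the universal cover of the configuration complex of two points on $K_5$, which Abrams \cite{Ab} observed to be a closed surface. A fibration of Mordell--Weil rank~$2$ would give a subgroup $\Z^2$ of its fundamental group. There is none, because with $10$ vertices, $30$ edges and $15$ squares the surface has Euler characteristic~$-5$.

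\end{document}
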